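\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.4ex}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cr}{C_r^*}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\zz}{\langle z\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\area}{area}

\title[Projections over a closed aspherical manifold]
{The Kadison--Kaplansky conjecture fails for a closed aspherical manifold}
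\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a closed aspherical manifold $M$ such that every rational
number in $(0,1)$ is the canonical trace of a projection in
$\Cr(\pi_1M)$. Thus the Kadison--Kaplansky conjecture fails for a group
with a finite classifying space. The algebra $\Cr(\pi_1M)$ is simple and
has real rank zero, and its $K_0$-group is not finitely generated. In
place of an infinite lamp group, the construction uses one nilpotent
group and the action of a thin subgroup of $\SL_2(\Z)$ on the torus.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Kadison--Kaplansky conjecture predicts that the reduced $C^*$-algebra
of a torsion-free group has no projections other than $0$ and $1$. It is
tied to index theory through the canonical trace. By Atiyah's $L^2$-index
theorem, this trace is an integer on the image of the Baum--Connes map of
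a torsion-free group, so surjectivity of that map implies the conjecture
\cite{At,BCH,Va}. An OpenAI preprint \cite{OAI2} disproves the conjecture
for a finitely generated torsion-free group. A companion preprint
\cite{OAI1} gives a projection of irrational trace for a group with
torsion, and Yu \cite{Yu} refines it to obtain any prescribed trace in
$(0,1)$. These statements leave open the case of most interest in
geometry, that of groups with a finite classifying space and, in
particular, of closed aspherical manifolds. We show that the conjecture
fails there too, and that a single manifold realizes all rational traces.

For a discrete group $G$, write $\tau_G$ for the canonical trace on
$\Cr(G)$. On the group ring it is the coefficient of the identity.

\begin{theorem}\label{thm:main}
There is a closed aspherical manifold $M$, with fundamental group $\pi$,
such that for every rational $r\in(0,1)$ some projection
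$e_r\in\Cr(\pi)$ has $\tau_\pi(e_r)=r$.
\end{theorem}

The projections are in fact abundant enough to span the algebra.

\begin{corollary}\label{cor:main}
The manifold can be chosen so that $\Cr(\pi)$ is simple and has real rank
zero; that is, the self-adjoint elements with finite spectrum are dense
among all self-adjoint elements. Moreover, neither $K_0(\Cr(\pi))$ nor
the cokernel of the Baum--Connes map $K_0(M)\to K_0(\Cr(\pi))$ is finitely
generated.
\end{corollary}

Both proofs are completed in Section~\ref{sec:prescribed}. The dimension
of $M$ is large, and we do not estimate it. Only countably many real
numbers can be traces of projections over closed manifolds, and we do not
decide whether an irrational one occurs in the aspherical case.

The conjecture holds for free groups \cite{PV}, for torsion-free
a-T-menable groups \cite{HK}, and for torsion-free hyperbolic groups
\cite{MY,Pu}. In the other direction, groups containing expanders
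\cite{Gr,Os} violate the Baum--Connes conjecture with coefficients
\cite{HLS}, and Sapir \cite{Sa} embedded such groups in fundamental groups
of closed aspherical manifolds. Those obstructions lie in a crossed
product and give no projection in the group algebra. Indeed, Alekseev and
Finn-Sell \cite{AF} show that some graphical small-cancellation groups
containing expanders satisfy the conjecture without coefficients. The
constructions of \cite{OAI1,Yu} bring the expanders into the group algebra
by means of an infinite abelian lamp group. Replacing finite lamps by
infinite cyclic ones would give free abelian subgroups of unbounded rank,
which a group with a finite classifying space cannot contain.

The plan of making expanders visible inside a group algebra comes from
\cite{OAI1,Yu}. Our main new ingredient is a way of doing so in finite
cohomological dimension. It rests on a labeled graph whose self-overlaps
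are finite trees, although the associated representation of the free
group is far from tempered. There is an analogy with nontempered
homogeneous spaces whose generic stabilizers are amenable; see \cite{BeKo}.
We also use graphical small cancellation in the form given by Gruber and
Sisto \cite{GS}, projections of Rieffel's type \cite{Ri}, Sapir's
embedding theorem, and the reflection trick of Davis \cite{Da}.

\subsection{Organization}
Section~\ref{sec:strategy} outlines the construction.
Section~\ref{sec:graph} builds the labeled graph, and
Section~\ref{sec:cover} uses a nilpotent cover of it to define a group
$G$. Section~\ref{sec:geometry} studies the Cayley graph of $G$ modulo a
central cyclic subgroup. Section~\ref{sec:projection} constructs a
projection over an arc of central characters and computes its trace.
Section~\ref{sec:finite} passes to a finite classifying space, and
Section~\ref{sec:prescribed} realizes the prescribed traces.

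\section{Strategy of construction}\label{sec:strategy}

In this section, we describe the steps of the proof and fix the order in
which the constants are chosen.

\smallskip\noindent\emph{Step 1: a graph that the group ring can detect.}
The translates of an expander in a Cayley graph overlap, and the lamps of
\cite{OAI1,Yu} serve to select a few of them. We use instead an element
$T$ of the group ring of a free group. Its powers tend to zero in the
regular representation, yet they preserve constant functions on our graph
up to small errors. By Haagerup's inequality, such an element exists when
the graph carries few different words. Two random vertices then share a
labeled neighborhood whose \emph{expected} size is large, which seems to
rule out small cancellation. For the points of order $p^k$ on the torus,
however, the shared neighborhood is always a tree of depth $O(k)$. We call
$k$ the level, and join all levels $k\ge K$ into one graph $\Theta$.

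\smallskip\noindent\emph{Step 2: a nilpotent cover.}
The shared trees are still as long as the shortest cycles. We lengthen the
cycles by passing to a cover whose deck group is nilpotent of large, but
fixed, class. This gives a small-cancellation group of finite dimension.
It has a central extension $G$ by an infinite cyclic group $\zz$, which
contains a nilpotent group $A\ni z$.

\smallskip\noindent\emph{Step 3: comparison with one copy of the cover.}
We embed $\ell^2(G)$, almost equivariantly, in a sum of representations
each of which involves at most one translate of the cover. Norm estimates
for $G$ thus reduce to estimates on a single graph.

\smallskip\noindent\emph{Step 4: a one-sided projection.}
Write $z=e^{2\pi it}$. For small $t>0$, the algebra $C^*(A)$ has a
projection $E_t$ of trace $t^d$. This family does not extend by zero
across $t=0$. We place $E_t$ on a level that tends to infinity as $t\to0$.
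Using $T$, we show that the resulting family, extended by zero for
$t\le0$, does come from an element of $\Cr(G)$.

\smallskip\noindent\emph{Step 5: closing up.}
We embed $G$ in a group with a finite classifying space, keeping $z$
central. In a central product of two such groups, one factor supplies a
family that begins at the left end of an arc, and the other supplies a
family that stops at the right end. Their product is a projection, and
its trace is a beta integral.

\subsection{Choosing the constants}
The matrices, the prime $p$, the set $\Omega$, and the constants $c,C_1$
of Section~\ref{sec:graph} come first. Next come $C_2,L,m$ and the number
of colors, then $n,C_3,C_4$, then $\lambda,\varphi,B$, and then two
exponents $j$ and $\ell$. The initial level $K$ is chosen last and is
always assumed large. The symbol $o(1)$ refers to $K\to\infty$ and is
uniform in the level $k\ge K$.

\section{A labeled graph with few words and small overlaps}\label{sec:graph}

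In this section, we construct the graph of Step~1. Paths without
backtracking are called reduced.

\subsection{Finite orbits on the torus}
The commutator subgroup of the free group generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ is free of
infinite rank and has no parabolic elements. It has finitely generated
subgroups of critical exponent arbitrarily close to $1$
\cite[Section~1]{BK}. Fix a basis, and a finite part $B_1$ of it that
generates a group of critical exponent greater than $1/2$. For some
$\eps_0>0$ and arbitrarily large $N$, we then have
\begin{equation}\label{eq:count}
 \#\{w\in\langle B_1\rangle:\norm w\le N\}\ge N^{1+\eps_0}.
\end{equation}
Let $\alpha_1,\alpha_2,\alpha_3,g_0$ be four further basis elements.
Together with $B_1$ they generate a convex cocompact group. Hence there
are $c_0>0$ and $\beta>1$ such that, in this group,
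\begin{equation}\label{eq:cc}
 \norm w\ge c_0\beta^{|w|},\qquad
 \norm{ww'}\ge c_0\norm w\norm{w'}\quad\text{if $ww'$ is reduced}.
\end{equation}

A finitely generated Zariski-dense subgroup of $\SL_2(\Z)$ surjects onto
$\SL_2(\Z/p^k)$ for all large primes $p$, and its Cayley graphs in these
quotients are expanders \cite[Theorem~1]{BV}. Apply this to the group
generated by $\alpha_2\alpha_1^{-1}$ and $\alpha_3\alpha_1^{-1}$, and fix
such a prime. Let $\Theta_k^0$ be the set of points of order exactly $p^k$
in $\R^2/\Z^2$, and put $N_k=|\Theta_k^0|=p^{2k}(1-p^{-2})$. There is
$\rho<1$ such that, for all $k$,
\begin{equation}\label{eq:gap}
 \norm{\tfrac13(\alpha_1+\alpha_2+\alpha_3)}\le\rho
 \quad\text{on the functions of mean zero on }\Theta_k^0.
\end{equation}
Choose $r_0$ with $\beta^{r_0-1}\ge p$, and put
\[
 g_1=g_0^{r_0},\qquad \gamma=p^{-1}g_1,\qquad
 B_0=\{\alpha_1,\alpha_2,\alpha_3,\gamma\}.
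\]

The \emph{torus graph} has vertex set $[0,1)^2$. For each
$s\in B_0\cup B_1$ and each vertex $x$, it has an edge \emph{over $s$}
starting at $x$. This edge ends at $sx\bmod1$ if $s\ne\gamma$, and at
$p^{-1}(g_1x\bmod1)$ if $s=\gamma$. These maps are injective, so reduced
paths lie over reduced words. Points of $\Theta_k^0$ have \emph{level}
$k$. Edges over $\gamma$ raise the level by one, and the others preserve
it. Let $\Theta^0$ be the subgraph spanned by the levels $k\ge K$.

Divide $[0,1)^2$ into a fine grid of half-open squares. The \emph{box
label} of an edge consists of its generator $s$ and the squares containing
its two endpoints. Suppose that two edges have the same box label. Let $v$
be the difference of their initial points and $v'$ that of their terminal
points. Then $v'-sv$, or $pv'-g_1v$ if $s=\gamma$, is an integer vector.
We choose the grid so fine that this vector has length less than one. Thus
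\begin{equation}\label{eq:linear}
 v'=sv.
\end{equation}

\begin{lemma}\label{lem:torus}
There are constants $c\in(0,1/8)$ and $C$ with the following properties.
\begin{enumerate}
\item Every cycle of $\Theta^0$ through a vertex of level $k$ has length
greater than $4ck$.
\item If two different reduced paths of length $2a$ have the same box
labels, their midpoints are distinct and at distance at most $C\beta^{-a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $k'$ be the lowest level on the cycle. Multiplying each vertex by
a suitable power of $p$ moves the cycle to level $k'$ and replaces
$\gamma$ by $g_1$. So the nontrivial element $w\in\SL_2(\Z)$ spelled by the
cycle fixes a point of order $p^{k'}$. Hence $p^{k'}$ divides
$\det(w-1)=2-\operatorname{tr}w$, which is nonzero because $w$ is not
parabolic. The length is therefore at least a constant multiple of $k'$.
It is also at least $k-k'$.

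(ii) A path is determined by its box labels and any one of its vertices,
so the difference $v$ of the midpoints is nonzero. By \eqref{eq:linear},
the differences at the two ends are $p^buv$ and $p^{b'}u'v$, where
$u,u'\in\SL_2(\Z)$ and $u'u^{-1}$ is reduced. The choice of $r_0$ gives
$p^b\norm u,\,p^{b'}\norm{u'}\ge c_0\beta^a$. Write $u^{-1}$ as an adjugate
in an orthonormal basis beginning with $v/|v|$. With \eqref{eq:cc}, this
gives
\[
 c_0\norm u\norm{u'}\,|v|\le\norm{u'u^{-1}}\,|v|
 \le|u'v|\,\norm u+\norm{u'}\,|uv|.
\]
So one of the two end differences has length at least
$c_0^2\beta^a|v|/2$. Both have length at most $2$.
\end{proof}

The next lemma is the only place where \eqref{eq:count} is used.

\begin{lemma}\label{lem:few}
There is a finite set $\Omega$ of reduced words in $B_1$, all of the same
length and all beginning and ending with the same letter, with the
following property. The set $\widetilde\Omega$ of box-label words read
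along paths of the torus graph over words of $\Omega$ satisfies
\[
 \kappa:=|\widetilde\Omega|/|\Omega|^2<1.
\]
\end{lemma}
\begin{proof}
Take a large $N$ as in \eqref{eq:count}. The words counted there have
length $O(\log N)$. Add at most two letters at each end to obtain reduced
words beginning and ending with a fixed letter, and keep the most frequent
length $a$. This gives $\Omega$ with $|\Omega|\ge c'N^{1+\eps_0}/\log N$
for a constant $c'>0$. By \eqref{eq:cc}, all subwords have norm $O(N)$.

The path from $x$ over a fixed $w\in\Omega$ visits points
$u_0x,\dots,u_ax$, where $\norm{u_bu_{b'}^{-1}}=O(N)$. Its box labels are
constant on the cells of the arrangement formed by the preimages of the
grid lines under the $u_b$. This arrangement consists of $O(a)$ closed
geodesics, and two distinct ones meet in $O(N)$ points. It therefore has
$O(a^2N)$ cells of all dimensions. Hence $\kappa=O(a^2N/|\Omega|)$, which
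tends to zero.
\end{proof}

\subsection{Colors and deletion}
We now color the edges over $B_0$ and delete a few vertices. Random
colorings were used for a similar purpose in \cite{Os,Yu}. The edges over
$B_1$ stay uncolored, so that Lemma~\ref{lem:few} remains available.

\begin{proposition}\label{prop:graph}
There is a constant $C_1$ with the following property. For each $m\ge2$
there is a finite set of colors such that, for all large $K$, there are a
computable coloring of the edges over $B_0$ and a computable connected
induced subgraph $\Theta\subseteq\Theta^0$ satisfying:
\begin{enumerate}
\item $\Theta_k=\Theta\cap\Theta_k^0$ has $(1-o(1))N_k$ vertices and is
connected by the edges over $\alpha_1,\alpha_2,\alpha_3$;
\item if two different reduced paths in $\Theta$ have the same box labels
and colors, and $k$ is the smaller of their initial levels, then each has
at most $C_1k$ edges, of which at most $k/m$ lie over $B_0$.
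\end{enumerate}
\end{proposition}
\begin{proof}
Choose $C_1$ so that $C\beta^{1-C_1k/2}<p^{-6k}$ for large $k$, and choose
$\nu>0$ with $2\nu(4C_1/c+2)\le1/m$.

First delete a vertex of level $k'$ if it is at distance less than
$p^{-3k}$ from a different vertex of some level $k\in[K,k']$. This can
happen only when $k'>3k$. The proportion deleted from each level is thus
$O(\sum_{k\ge K}p^{2k}p^{-6k})=o(1)$.

Next color the edges over $B_0$ independently and uniformly with $b$
colors. Consider two different reduced paths of $\Theta^0$ with the same
box labels and with initial levels $k\le k'$. Suppose that they have
length at most $ck$ and at least $\nu k$ edges over $B_0$. If their colors
also agree, delete the initial vertex of the second path.

Both paths are simple by Lemma~\ref{lem:torus}(i), and their edges at the
same position are different. Each edge occurs in at most two of the
equations between colors, so at least a third of these equations involve
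disjoint pairs of edges. The colors therefore agree with probability at
most $b^{-\nu k/3}$. Let $\Delta=2|B_0\cup B_1|$. For a given $k$, a given
vertex starts the second path of at most $\Delta^kN_k$ pairs. It is thus
deleted on account of level $k$ with probability at most $q^{-k}$, where
$q\to\infty$ as $b\to\infty$.

Let $Z_{k,k'}$ be the proportion of level $k'$ deleted on account of level
$k$. We claim that, for large $b$,
\begin{equation}\label{eq:fail}
 \Pr(Z_{k,k'}>2^{-k})\le2^{-k-k'}.
\end{equation}
For $k'\le4k$, this is Markov's inequality. For $k'>4k$, condition on the
colors in levels at most $2k$. This fixes the colors of the first path and
leaves those of the second path free, so the bound $q^{-k}$ still holds.
Each deletion event is now independent of all but $\Delta^k$ of the
others. The conditional variance of $Z_{k,k'}$ is therefore at most
$q^{-k}\Delta^k/N_{k'}$, and Chebyshev's inequality gives \eqref{eq:fail}.

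The expected number of events in \eqref{eq:fail} that occur is less than
one. Each event depends on finitely many colors. By \eqref{eq:fail}, the
conditional expectation of this number, given finitely many colors, is a
computable real. Choose the colors one at a time, keeping it below one.
The result is a computable coloring with $Z_{k,k'}\le2^{-k}$ for all
$k,k'$.

Each level has now lost a proportion $o(1)$. By \eqref{eq:gap}, the edges
over the $\alpha_a$ connect all but a proportion $o(1)$ of its vertices.
Keep only this largest component. Most edges over $\gamma$ survive, so
the resulting graph $\Theta$ is connected and satisfies (i).

For (ii), take the first $\lceil C_1k\rceil$ edges of the two paths, or
all edges if there are fewer. Cut them into at most $4C_1/c+2$ segments of
length at most $ck/2$. If a segment of the lower path starts at a level in
$[k/2,2k]$, the second deletion ensures that it has fewer than $2\nu k$
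edges over $B_0$. By induction and the choice of $\nu$, there are at most
$k/m$ such edges in total, and the lower path never leaves these levels.
If there were $\lceil C_1k\rceil$ edges, Lemma~\ref{lem:torus}(ii) would
give two distinct vertices at distance less than $p^{-6k}$, one of level
at most $2k$. The first deletion excludes this.
\end{proof}

\section{The nilpotent cover and the group \texorpdfstring{$G$}{G}}\label{sec:cover}

In this section, we carry out Step~2. Put
\[
 C_2=4(C_1+1),\qquad L=100C_2,
\]
fix an integer $m\ge L/(2c)$, and take $\Theta$ from
Proposition~\ref{prop:graph}.

\subsection{Letters and weights}
Each edge over $\gamma$ will also receive a \emph{class} in
$\{0,\pm1,\pm i\}^2$, chosen in Section~\ref{sec:projection}. A
\emph{symbol} is a box label together with a color and a class, where
these apply. Spell each symbol by a word in letters used for no other
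purpose and used only once. This word has length $2$ for symbols over
$B_1$ and length $2m$ for symbols over $B_0$. Let $F$ be the free group on
the finitely many letters. We identify symbols with elements of $F$.

Subdivide the edges of $\Theta$ so that each part carries one letter. If
the original edge starts at level $k$, give each part the \emph{weight}
$1/(C_2k)$. Two subdivided paths with the same label extend to paths of
whole edges with the same label. Proposition~\ref{prop:graph}(ii) bounds
their length by $2(C_1+1)k$ letters and keeps them in levels at least
$k/2$. Hence
\begin{equation}\label{eq:pieces}
 \text{two different reduced paths with the same label have weight at most }1.
\end{equation}

\subsection{The nilpotent group}
Let $\mathcal R$ be the ring of real upper triangular $n\times n$ matrices
with constant diagonal, and let $U\subseteq\mathcal R$ be the group of
those with diagonal $1$. Put $d=\dim U=n(n-1)/2$. The integer points
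$U_\Z$ act on the torus $\mathbb T=\mathcal R/\mathcal R_\Z$ by left
multiplication. Define
\[
 A=\widehat{\mathbb T}\rtimes U_\Z,\qquad\text{so that}\qquad
 C^*(A)=C(\mathbb T)\rtimes U_\Z.
\]
Let $t$ be the diagonal coordinate on $\mathbb T$. The character
$z=e^{2\pi it}$ is central in $A$. The groups $A$ and $\bar A=A/\zz$ are
finitely generated, torsion-free, and nilpotent, so they have finite
classifying spaces. We generate $A$ by the elementary matrices and the
off-diagonal coordinate characters. These suffice because $z$ is a
commutator of two of them. Each is nontrivial in $\bar A$.

For $q>0$, let $\delta_q$ be the automorphism of $\mathcal R$ that
multiplies the $(a,b)$ entry by $q^{b-a}$. When $q$ is an integer,
$q^n\delta_q^{-1}$ preserves $\mathcal R_\Z$. Its dual map, together with
$\delta_q|_{U_\Z}$, defines an injective endomorphism of $A$, again
denoted $\delta_q$. It sends $z$ to $z^{q^n}$ and is injective on $\bar A$.

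We assign a \emph{holonomy} $\hol(e)\in A$ to each edge of $\Theta$, and
extend it multiplicatively to paths. It is trivial on the edges over the
$\alpha_a$. On the edges over $\gamma$ it is chosen in
Section~\ref{sec:projection}.

\begin{lemma}\label{lem:hol}
There are $n$ and $C_3$ with the following property. Given any computable
holonomy on the edges over $B_0$, one can compute holonomies in $U_\Z$ for
the edges over $B_1$, with entries at most $e^{C_3k}$ in absolute value at
level $k$, such that every cyclically reduced closed path with top level
$k$ and fewer than $Lk$ letters has holonomy outside $\zz$.
\end{lemma}
\begin{proof}
Such a path has fewer than $Lk/(2m)\le ck$ edges over $B_0$. It therefore
stays in levels at least $k/2$, and all cycles in its image have length
greater than $2ck$. Cut it into at most $q_0=2L/c+1$ arcs of length at most
$ck$. Each arc is simple, and any two have connected or empty
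intersection. The endpoints of the arcs and of their intersections divide
the image into segments. The path traverses segments at most $q_1$ times,
where $q_1$ depends only on $q_0$.

The segments containing no edge over $B_1$ form a forest. Extend it to a
spanning tree of the image. In the corresponding basis of the fundamental
group, the path is a nontrivial word of length at most $q_1$. Each segment
outside the tree contains an edge over $B_1$. By varying the holonomies of
these edges in $U$, we can therefore give the basis elements arbitrary
values in $U$.

Free groups are residually torsion-free nilpotent. So we may choose $n$
such that no nontrivial word of length at most $q_1$ is a law of $U$.
Consider the image of the holonomy of the path in $U$, as a function of
the entries of the unknown matrices. One of its off-diagonal entries is
then a nonzero polynomial, of degree less than $n$.

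An edge of level $k$ lies on at most $e^{O(k)}$ of the paths in question.
Choose the unknown matrices one at a time, so that all these polynomials
remain nonzero in the remaining variables. When the entries of one matrix
range over a grid of side $e^{C_3k}$, each polynomial forbids a fraction at
most $ne^{-C_3k}$ of the choices. For large $C_3$ some choice is allowed,
and it can be found by a finite search.
\end{proof}

\subsection{The group}
Fix $o\in\Theta_K$. Our choice of holonomy will ensure that the closed
paths at $o$ realize all of $A$. Let $\mathcal P$ be the connected cover
of $\Theta$ with vertices $(a,x)$, where $a\in A$, and with an edge from
$(a,x)$ to $(a\hol(e),y)$ for each edge $e$ from $x$ to $y$. We subdivide
it as above. Put $\bar{\mathcal P}=\zz\backslash\mathcal P$, and define
\begin{equation}\label{eq:G}
 G=\bigl((F\times\zz)*_{\zz}A\bigr)\big/
 \langle\!\langle\lab(w)\hol(w)^{-1}:w\in\pi_1(\Theta,o)\rangle\!\rangle,
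 \qquad \bar G=G/\zz.
\end{equation}
Then $\bar G$ is the quotient of $F$ by the labels of the closed paths in
$\bar{\mathcal P}$. By Lemma~\ref{lem:hol}, every simple cycle $\sigma$ of
$\bar{\mathcal P}$ satisfies
\begin{equation}\label{eq:cycles}
 (\text{number of letters of }\sigma)\cdot
 (\text{least weight on }\sigma)\ge100.
\end{equation}

\section{Geometry of the sheets}\label{sec:geometry}

In this section, we show that $\bar G$ has a finite-dimensional
classifying space and carry out Step~3. Let $X$ be the Cayley graph of
$\bar G$ with respect to the letters. It is bipartite, since all symbols
have even length.

A \emph{piece} is a word read on two paths of $\bar{\mathcal P}$ that are
not related by a label-preserving automorphism. Such paths have different
images in $\Theta$. By \eqref{eq:pieces} and \eqref{eq:cycles}, a piece on
a simple cycle occupies at most $1/100$ of its length. In particular, the
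graphical condition $Gr'(1/6)$ holds. We use two consequences, from
\cite[Section~2]{GS}.
\begin{enumerate}[label=(\alph*)]
\item The map $\bar{\mathcal P}\to X$ is an isometric embedding with
convex image.
\item Two geodesics of $X$ that form a simple closed curve bound a
\emph{ladder}. This is a sequence of one or more faces, each bounded by a
simple cycle of $\bar{\mathcal P}$. Consecutive faces share one arc, which
is a piece, and the rest of each face consists of one side on each
geodesic.
\end{enumerate}
By (a), $\bar A$ embeds in $\bar G$. We call the translates
$g\bar{\mathcal P}$, indexed by $\bar G/\bar A$, the \emph{sheets}. Each
sheet has its own weights. By \eqref{eq:pieces}, a reduced path lying in
two different sheets has weight at most $1$ in both. In a ladder, each
side of a face has at most half of its length. It therefore has at least
$48/100$ of its length, and weight at least $48$ in the sheet of that face.

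\subsection{Depth and exit points}
Fix a geodesic spanning tree of $X$ rooted at $1$, and let $\sigma_x$ be
its path from $x$ to $1$. If $x$ lies in a sheet $P$, then $\sigma_x\cap P$
is an initial segment of $\sigma_x$ by convexity. Its weight in $P$ is the
\emph{depth} $d_P(x)$, and its last vertex $x_P$ is an \emph{exit point}
of $P$. A vertex of $P$ is \emph{shallow} if its depth is at most $3$.

\begin{lemma}\label{lem:depth}
\begin{enumerate}
\item A vertex has depth greater than $1$ in at most one sheet.
\item An edge outside the spanning tree lies in a sheet in which both its
endpoints have depth at least $47$.
\item If $P$ has more than one exit point, then all its exit points have
depth greater than $1$ in one sheet $Q\ne P$.
\item The shallow vertices of a sheet span a forest. For a constant $C_4$,
at most $e^{C_4k}$ of them have level $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
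For (i), the shorter of the two initial segments would lie in both sheets.

Let $e=\{x,y\}$ be an edge outside the tree, with $y$ nearer to $1$. The
geodesics $\sigma_x$ and $e\sigma_y$ bound a ladder up to the point where
they merge. Its first face gives (ii).

For (iii), suppose that $e=\{x,y\}$ is an edge of $P$ with $x_P\ne y_P$.
It is not a tree edge. Not all faces of its ladder belong to $P$, since
otherwise the two geodesics would merge inside $P$. Take the first face
belonging to another sheet $Q$. Both its sides begin in $P$, and their
parts in $P$ have weight at most $1$ in $Q$. So $x_P$ and $y_P$ lie on
these sides and have depth at least $47$ in $Q$. By (i), $Q$ is determined
by either of the two exit points. Since $P$ is connected, (iii) follows.

By (iii), any two exit points are joined by a path of weight at most $1$.
All shallow vertices thus lie in a weighted ball of radius $4$. By
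\eqref{eq:cycles}, this ball contains no cycle. Passing from level $k'$ to
level $k'+1$ costs weight $2m/(C_2k')$. A path of weight at most $8$ from
level $k$ therefore stays in levels $O(k)$ and has length $O(k)$. This
gives the count in (iv).
\end{proof}

\begin{proposition}\label{prop:aspherical}
Attach to the wedge of $B\bar A$ and the rose on the letters one $2$-cell
$\lab(w)\hol(w)^{-1}$ for each $w$ in a basis of $\pi_1(\Theta,o)$. The
resulting complex is a classifying space for $\bar G$. The element $z$ has
infinite order in $G$, and $A$ embeds in $G$.
\end{proposition}
\begin{proof}
The complex is homotopy equivalent to the double mapping cylinder of the
maps from $\Theta$ to the rose and to $B\bar A$. Its universal cover is
$X$ with a contractible space attached along each sheet. It suffices to
show that $\bigoplus_PH_1(P)\to H_1(X)$ is injective.

Let the \emph{height} of a sheet be its distance from $1$. Suppose that
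$x\in P\cap Q$, where $P\ne Q$ and $d_P(x)>3$. Then $x_Q$ has depth greater
than $2$ in $P$. By Lemma~\ref{lem:depth}(i) and (iii), every exit point
of $Q$ has positive depth in $P$. A point of $Q$ nearest to $1$ is an exit
point, so $Q$ is higher than $P$.

Now suppose that a finite sum of nonzero cycles in distinct sheets
vanishes, and let $P$ be a highest one of these sheets. By
Lemma~\ref{lem:depth}(iv), its cycle contains an edge with an endpoint of
depth greater than $3$. That edge must occur in another of the sheets,
which is then higher. This contradiction proves asphericity.

The circle bundle $BA\to B\bar A$ extends trivially over the rose. Extend
it over each $2$-cell so that the corresponding relator of \eqref{eq:G}
bounds a disc. The total space has fundamental group $G$. Since the base
is aspherical, the fiber is $\pi_1$-injective. As $\bar A$ embeds in
$\bar G$, it follows that $A$ embeds in $G$.
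\end{proof}

\subsection{Lifting to one sheet at a time}
Attach trees to $\mathcal P$ so that each vertex has one incoming and one
outgoing edge for each letter. Call the result $\Sigma$. The group $A$
acts freely on $\Sigma$ on the left, and $F$ acts on the right. There is
an equivariant map $\Sigma\to G$ sending $(1,o)$ to $1$, and it is
injective on $\mathcal P$. Put
\[
 \Xi=(G\times_A\Sigma)\sqcup(\zz\times F).
\]
Multiplication gives an $F$-equivariant map $\pr\colon\Xi\to G$. The set
$G\times_A\Sigma$ consists of one copy of $\Sigma$ for each sheet. In each
copy, $\mathcal P$ maps bijectively onto the preimage of that sheet in
$G$. We call a vertex of $G\times_A\mathcal P$ shallow if its image is
shallow in the corresponding sheet.

Whenever a group acts on the right on a set, we let it act on $\ell^2$ of
that set by $(g\xi)(x)=\xi(xg)$. We realize reduced group $C^*$-algebras
and group von Neumann algebras in this way.

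\begin{proposition}\label{prop:lift}
For $\theta\in[2,3]$ there are sections $\varsigma_\theta\colon G\to\Xi$
of $\pr$ such that $\varsigma_\theta(\pr y)=y$ for every vertex
$y\in G\times_A\mathcal P$ that is not shallow. Let
$V_\theta\delta_x=\delta_{\varsigma_\theta(x)}$. The isometry
\[
 V\colon\ell^2(G)\to L^2([2,3];\ell^2(\Xi)),\qquad
 (V\xi)(\theta)=V_\theta\xi,
\]
satisfies $\norm{Vs-sV}\le2K^{-1/2}$ for every letter $s$.
\end{proposition}
\begin{proof}
Let $x\in G$ have image $\bar x\in X$. Take the shortest initial segment of
$\sigma_{\bar x}$ that ends with a path of weight at least $\theta$ in some
sheet $P$. The sheet is unique, since $\theta>1$. Lift this segment to a
path in $G$ starting at $x$. Its endpoint has a unique preimage in the
copy of $\mathcal P$ belonging to $P$. Lift the path backwards to $\Xi$
from that preimage, and let $\varsigma_\theta(x)$ be the point reached. If
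there is no such segment, use all of $\sigma_{\bar x}$. Its lift ends at
some $z^a$, and we lift backwards from $(z^a,1)\in\zz\times F$.

If $d_P(\bar x)\ge\theta$, the chosen segment lies in $P$, and the chosen
sheet is $P$. So $\varsigma_\theta(x)$ lies in the corresponding copy of
$\mathcal P$. This proves the first assertion.

Consider an edge from $x$ to $y=xs^{\pm1}$. We ask when
$\varsigma_\theta(y)=\varsigma_\theta(x)s^{\pm1}$. If the edge is not over
the spanning tree, this holds by Lemma~\ref{lem:depth}(ii). Suppose that
$\bar y$ is the successor of $\bar x$ on $\sigma_{\bar x}$. If $\bar x$ has
depth less than $\theta$ in every sheet containing it, the two
constructions use the same endpoint and sheet, and equality holds. It also
holds if both $\bar x$ and $\bar y$ have depth at least $\theta$ in one
sheet. So it can fail only when $d_P(\bar y)<\theta\le d_P(\bar x)$, where
$P$ is the unique sheet with $d_P(\bar x)>1$. These $\theta$ form a set of
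measure at most $1/K$. Finally, the vectors $(Vs-sV)\delta_x$ are supported
over different points of $G$. They are therefore orthogonal, and each has
squared norm at most $2/K$.
\end{proof}

\section{The one-sided projection and its trace}\label{sec:projection}

In this section, we choose the remaining data and carry out Step~4. Let
$t\in(-1/2,1/2]$ be the spectral parameter of $z=e^{2\pi it}$. For a group
with central subgroup $\zz$, the conditional expectation onto the von
Neumann algebra of $\zz$ is tracial. We write its value on $a$ as a
function $\tau_t(a)$.

\begin{theorem}\label{thm:onesided}
The data can be chosen computably so that, for some $t_*\in(0,1/2)$, there
is a self-adjoint $e\in\Cr(G)$ with the following properties:
\begin{enumerate}
\item $\one_{[-t_*,0]}(t)\,e=0$;
\item $\one_{(0,t_*]}(t)\,e$ is a projection, and $\tau_t(e)=t^d$ for
$0<t\le t_*$.
\end{enumerate}
\end{theorem}

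\subsection{Projections in the nilpotent group algebra}
For $t>0$, put $M=t^{-1/n}$. The map $y\mapsto ty$ sends $U$ to the fiber
of $\mathbb T$ over $t$, and it is $U_\Z$-equivariant. If $y$ ranges over
$\delta_M$ of a fixed compact set, the entries of $ty$ are $O(t^{1/n})$.
For small $t$, such a set therefore injects into $\mathbb T$. Let $f,f'$ be
real continuous functions on $U$ supported in such a set. Then
\[
 [f,f']=\sum_{u\in U_\Z}f\cdot u(f')\cdot u
\]
defines an element of the fiber of $C^*(A)$ over $t$. Products of these
elements can be computed in $C_0(U)\rtimes U_\Z$. With the periodic
function $n_f(y)=\sum_uf(uy)^2$, this gives $[f,f]^2=n_f[f,f]$ and
\begin{equation}\label{eq:rankone}
 \norm{[f,f']}^2\le\sup n_f\cdot\sup n_{f'}.
\end{equation}

Fix $f\in C_c^\infty(U)$ with $\int f^2=1$. Here Haar measure is Lebesgue
measure in the entries, so $U_\Z$ has covolume one. Put
\[
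 d'=\sum_{a<b}(b-a),\qquad f_t(y)=M^{-d'/2}f(\delta_M^{-1}y).
\]
By convergence of Riemann sums, $n_{f_t}\to1$ uniformly as $t\to0$. For
small $t>0$, put $h_t=f_t/\sqrt{n_{f_t}}$ and $E_t=[h_t,h_t]$. Then $E_t$
is a projection. Write $E$ for this family, so that $\psi E\in C^*(A)$ for
every continuous $\psi$ with compact support in a small interval
$(0,t_0)$. Since $n_{h_t}=1$,
\begin{equation}\label{eq:traceE}
 \tau_t(E)=t^d\int_Uh_t^2=t^d.
\end{equation}
For $u\in U_\Z$ we have $(u-1)E_t=[u(h_t)-h_t,h_t]$. By
\eqref{eq:rankone},
\begin{equation}\label{eq:invariant}
 \norm{(u-1)E_t}\to0\qquad\text{as }t\to0\text{ and }\delta_M^{-1}u\to1.
\end{equation}

Fix an integer $\lambda>2e^{C_3+C_4}$ and put $t_k=\lambda^{-nk}$. Choose
a smooth $\varphi\ge0$ supported in $[\lambda^{-n},\lambda^n]$ such that
the functions $\varphi_k(t)=\varphi(t/t_k)$ satisfy
$\sum_{k\in\Z}\varphi_k^2=1$ on $(0,\infty)$. We take $f$ and $\varphi$ to
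be computable, together with their derivatives.

\begin{lemma}\label{lem:approx}
There are an integer $B$ and computable sequences $a_k,a_k'\in\Q(i)[A]$,
of $\ell^1$-norm at most $B$ and supported on elements with coordinates of
size $e^{O(k)}$, such that
\[
 \norm{a_k-\varphi_kE}+\norm{a_k'-\varphi_k\varphi_{k+1}E}\to0.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:rankone}, we may replace $E_t$ by $[f_t,f_t]$. In
$\varphi_k[f_t,f_t]$, only $O(\lambda^{kd'})$ elements $u$ have a nonzero
coefficient. Rescale the diagonal coordinate of $\mathbb T$ by $t_k$ and
the $(a,b)$ coordinate by $t_k\lambda^{k(b-a)}\le1$. In the new
coordinates, each coefficient is $\lambda^{-kd'}$ times a function from a
fixed bounded subset of $C_c^\infty(\R^{d+1})$. Its Fourier series on
$\mathbb T$ therefore has $\ell^1$-norm $O(\lambda^{-kd'})$. The
frequencies exceeding $k$ times the inverse scales contribute
$o(\lambda^{-kd'})$. Discard them and round the other coefficients. The
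second sequence is treated in the same way.
\end{proof}

\subsection{The edges between levels}
Consider the $N_k$ edges over $\gamma$ that start in $\Theta_k^0$. Give
them independent classes $(\eps(e),\eps'(e))$ and holonomies $\hol(e)$,
with a common rational law such that
\[
 \mathbb E[\eps(e)\hol(e)]=\frac{a_k}{4B},\qquad
 \mathbb E[\eps'(e)\hol(e)]=\frac{a_k'}{4B}.
\]
Such a law is obtained by splitting each coefficient into nonnegative
multiples of $\pm1$ and $\pm i$, and giving the remaining probability to
class $(0,0)$ and holonomy $1$.

Let $y\in\C[A]$ be the difference between either empirical mean and its
expectation. It is an average of $N_k$ independent centered terms of
$\ell^1$-norm at most $2$. In the expansion of
$\mathbb E\,\tau_A((y^*y)^{2k})$, only terms in which every edge is
repeated survive. This expectation is thus at most $(4k)^{4k}N_k^{-2k}$.
So we can find, by a finite search, a choice for which both moments are at
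most $(8k)^{4k}N_k^{-2k}$. Since $A$ is nilpotent, $(y^*y)^k$ has support
of size $e^{O(k)}$. Comparing its $\ell^1$- and $\ell^2$-norms gives
\[
 \norm y^{2k}\le e^{O(k)}\tau_A((y^*y)^{2k})^{1/2},
 \qquad\text{so}\qquad \norm y=O(kp^{-k}).
\]

Restrict these choices to $\Theta$. Then change the holonomy of a bounded
number of edges from level $K$ to level $K+1$, so that $1$ and all the
generators of $A$ occur. Each level is connected by edges of trivial
holonomy, so the closed paths at $o$ now realize all of $A$. These changes
affect the empirical means by $o(1)$. Finally apply Lemma~\ref{lem:hol}.
The group $G$ is now completely defined.

\subsection{Estimates on one sheet}
Let $\mathsf C$ be the projection of $\ell^2(\Sigma)$ onto the vertices
$(a,x)$ that come from the original, unsubdivided graph. We call these
the \emph{core vertices}. If $w$ is a reduced word in the symbols, then
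$\mathsf Cw\mathsf C$ follows the path labeled $w$ in $\mathcal P$ when
that path exists, and is zero otherwise. A reduced path cannot return from
an attached tree. Hence compression by $\mathsf C$ is multiplicative on
reduced concatenations.

Define isometries $J_k\colon\ell^2(A)\to\ell^2(\Sigma)$ and an operator $J$
by
\[
 J_k\delta_a=|\Theta_k|^{-1/2}\sum_{x\in\Theta_k}\delta_{(a,x)},
 \qquad J=\sum_{k\ge K}J_k\varphi_kE.
\]
Then $J^*J=\sum_{k\ge K}\varphi_k^2E$. This has norm one and equals $E$
for $0<t\le t_K$.

\begin{lemma}\label{lem:Z}
For every $\eps>0$ there is a linear combination $Z$ of nonempty reduced
words in the symbols over $B_0$, independent of $K$, such that
$\norm{\mathsf CZ\mathsf C-JJ^*}\le\eps+o(1)$.
\end{lemma}
\begin{proof}
Let $R$ be one third of the sum of all symbols over
$\alpha_1,\alpha_2,\alpha_3$. On level $k$, the operator
$\mathsf CR\mathsf C$ is the compression to $\Theta_k$ of the operator in
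\eqref{eq:gap}, tensored with the identity of $\ell^2(A)$. Only a
proportion $o(1)$ of the vertices was deleted. So for fixed $j$,
\[
 \Bigl\lVert\mathsf CR^j\mathsf C-\sum_kJ_kJ_k^*\Bigr\rVert\le\rho^j+o(1).
\]
Let $D=4Bp\sum_s\eps(s)s$ and $D'=4Bp\sum_s\eps'(s)s$, where $s$ runs over
the symbols over $\gamma$. Their compressions have norm at most $4Bp$.
Since $N_{k+1}=p^2N_k$, the preceding subsection gives
\[
 J_k^*DJ_{k+1}=\varphi_kE+o(1),\qquad
 J_k^*D'J_{k+1}=\varphi_k\varphi_{k+1}E+o(1),
\]
and all other entries of this form vanish. Put
\[
 Z=R^jDR^jD^*R^j+R^jD'R^j+(R^jD'R^j)^*.
\]
All concatenations here are reduced. Up to $O(\rho^j)+o(1)$, the
compression of $Z$ is therefore
$\sum_{k,k'}J_k\varphi_k\varphi_{k'}EJ_{k'}^*=JJ^*$. Take $j$ large.
\end{proof}

We now remove the compression. With $\Omega$ as in Lemma~\ref{lem:few},
put
\[
 T=|\Omega|^{-1}\sum_{w\in\widetilde\Omega}w\in\C[F].
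\]
Concatenations of words of $\widetilde\Omega$ are reduced and distinct.
Thus $T^\ell$ has squared $\ell^2$-norm $\kappa^\ell$ and is supported on a
sphere of radius $O(\ell)$. Haagerup's inequality \cite{Ha} bounds the
reduced norm of an element supported on the sphere of radius $a$ by $a+1$
times its $\ell^2$-norm. Hence
\begin{equation}\label{eq:haagerup}
 \eps_\ell:=\norm{T^\ell}_{\Cr(F)}=O((\ell+1)\kappa^{\ell/2}).
\end{equation}

\begin{lemma}\label{lem:T}
There is a constant $c_*$, independent of $K$ and $\ell$, such that on
$\ell^2(\Sigma)$ we have $\norm{T^\ell}\le c_*$ and, for $Z$ as in
Lemma~\ref{lem:Z},
\[
 \norm{T^{*\ell}(Z-\mathsf CZ\mathsf C)T^\ell}\le3c_*\eps_\ell\norm Z_1.
\]
For each $\ell$ there is $\zeta_\ell\ge1$, independent of $K$, with
$J^*T^\ell T^{*\ell}J=\zeta_\ell J^*J+o(1)$.
\end{lemma}
\begin{proof}
Let $F_1\le F$ be generated by the symbols over $B_1$. Let $\mathsf Q$
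project onto the union of the $F_1$-orbits of the core vertices. It
commutes with $T$. A nonempty cyclically reduced word in these symbols can
label a closed path only at a core vertex. So $F_1$ acts freely on the
other orbits, and $\norm{(1-\mathsf Q)T^\ell}\le\eps_\ell$.

On the range of $\mathsf Q$, the Schreier graph of $F_1$ consists of the
core vertices with subtrees of the Cayley tree attached. A path
contributing to $T^\ell$ consists of $\ell$ blocks from
$\widetilde\Omega$. The paths that avoid the core contribute norm at most
$\eps_\ell$. Sort the other paths by the first and last blocks that meet
the core. The $a$ blocks before these and the $b$ blocks after them lie in
attached trees, and contribute factors of norm at most $\eps_a$ and
$\eps_b$. The blocks strictly between them lie in the core and contribute
a power of $\mathsf CT\mathsf C$. This operator is an average of partial
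isometries, one for each word of $\Omega$. All matrix entries are
nonnegative, so
\[
 \norm{T^\ell}\le\sup_a\eps_a+\norm T_1^2\Bigl(\sum_{a\ge0}\eps_a\Bigr)^2
 =:c_*<\infty.
\]

Start at a vertex in the range of $\mathsf Q$ and read a nonempty reduced
word in the symbols over $B_0$. Either the entire path lies in
$\mathcal P$, or it ends in an attached tree, having moved away from
$\mathcal P$ along a letter belonging to a symbol over $B_0$. In the second
case its endpoint is outside the range of $\mathsf Q$. Thus
$\mathsf QZ\mathsf Q=\mathsf CZ\mathsf C$, and the second estimate follows.

For a reduced word $w$ in the symbols over $B_1$, let $\area(w)$ be the
area of the set of points of the torus graph from which $w$ can be read.
This set is a finite union of polygons. The sets $\Theta_k$ are
equidistributed as $K\to\infty$, so $w$ can be read in $\Theta$ from a
proportion $\area(w)+o(1)$ of $\Theta_k$. The holonomy along each such path
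acts as $1+o(1)$ on $\varphi_kE$, by \eqref{eq:invariant} and the choice of
$\lambda$. Hence $J_k^*wJ_k\varphi_kE=\area(w)\varphi_kE+o(1)$. The word $w$
preserves levels, and at most two functions $\varphi_k$ are nonzero at any
$t$. Therefore
\[
 J^*wJ=\area(w)J^*J+o(1).
\]
Expanding $T^\ell T^{*\ell}$ in reduced words defines $\zeta_\ell$. From
each point of the torus there is exactly one path over each word of
$\Omega^\ell$. So $J^*T^\ell J=J^*J+o(1)$, and the Cauchy--Schwarz
inequality gives $\zeta_\ell\ge1$.
\end{proof}

\subsection{Passage to the group}
The operators $J_k$ and $J$ commute with the left action of $A$. They
induce operators $\widetilde J_k,\widetilde J\colon
\ell^2(G)\to\ell^2(G\times_A\Sigma)$, which are direct sums of copies of
them. Let $g_x\in G$ be the image of $(1,x)$, and put
\[
 v_k=|\Theta_k|^{-1/2}\sum_{x\in\Theta_k}g_x^{-1}\in\C[G],
 \qquad W_0=\sum_{k\ge K}v_k\varphi_kE.
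\]

\begin{lemma}\label{lem:anchor}
The sum $W_0$ converges strongly in the von Neumann algebra of $G$, and
$\norm{V_\theta W_0-\widetilde J}=o(1)$ uniformly in $\theta$.
\end{lemma}
\begin{proof}
Let $\pr_k$ be the operator $\delta_y\mapsto\delta_{\pr y}$, restricted to
the core vertices of level $k$ in all sheets. Each point of $G$ has
$|\Theta_k|$ such preimages, so $\norm{\pr_k}=|\Theta_k|^{1/2}$. Also
$v_k=\pr_k\widetilde J_k$. Let $\mathsf S$ project onto the shallow
vertices. Proposition~\ref{prop:lift} gives
\[
 V_\theta v_k-\widetilde J_k=(V_\theta\pr_k-1)\,\mathsf S\widetilde J_k.
\]
In one sheet, the shallow core vertices of level $k$ form at most
$e^{C_4k}$ orbits of $\zz$. The compression of $\varphi_k^2E$ to a coset
of $\zz$ in $A$ is $\tau_t(\varphi_k^2E)$. By \eqref{eq:traceE}, its norm
is at most $t_{k-1}^d$. Hence
\[
 \norm{\mathsf S\widetilde J_k\varphi_kE}^2
 \le e^{C_4k}t_{k-1}^d/|\Theta_k|,
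 \qquad
 \norm{(V_\theta v_k-\widetilde J_k)\varphi_kE}
 \le2\bigl(e^{C_4k}t_{k-1}^d\bigr)^{1/2}.
\]
By the choice of $\lambda$, the sum of the last bounds over $k\ge K$ is
$o(1)$. The sum defining $\widetilde J$ converges strongly and $V_\theta$
is an isometry, so both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Fix a small $\eps>0$. Choose $Z$ by Lemma~\ref{lem:Z}, with tolerance
$\eps/c_*^2$. By \eqref{eq:haagerup}, we may then choose $\ell$ so that
$3c_*\eps_\ell\norm Z_1<\eps$. Put
\[
 Y=\zeta_\ell^{-1}T^{*\ell}ZT^\ell\in\C[F],\qquad
 W=\zeta_\ell^{-1/2}T^{*\ell}W_0.
\]
The element $Y$ does not depend on $K$. On $\ell^2(\zz\times F)$ its norm
is at most $\eps_\ell^2\norm Z_1<\eps$. Together with Lemmas~\ref{lem:Z}
and~\ref{lem:T}, this gives, on $\ell^2(\Xi)$,
\[
 \norm{Y-\zeta_\ell^{-1}T^{*\ell}\widetilde J\widetilde J^*T^\ell}
 \le2\eps+o(1).
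\]
The isometry $V$ intertwines each fixed element of $\C[F]$ up to $o(1)$.
By Lemma~\ref{lem:anchor},
\[
 V^*(1\otimes\widetilde J\widetilde J^*)V
 =\int_2^3V_\theta^*\widetilde J\widetilde J^*V_\theta\,d\theta
 =W_0W_0^*+o(1).
\]
Similarly, $W_0^*wW_0=\widetilde J^*w\widetilde J+o(1)$ for each fixed
$w\in F$. Thus, on $\ell^2(G)$,
\begin{equation}\label{eq:final}
 \norm{Y-WW^*}\le2\eps+o(1),\qquad
 W^*W=\sum_{k\ge K}\varphi_k^2E+o(1).
\end{equation}

Fix $K$ large, put $t_*=t_K$, and replace $Y$ by its self-adjoint part.
Let $e=\chi(Y)\in\Cr(G)$, where $\chi$ is a continuous real function equal
to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. The spectral
projections of $z$ are central. For $t\le0$ we have $W=0$, so
\eqref{eq:final} gives $e=0$ there. For $0<t\le t_*$ we have $W=WE$, and
$W^*W$ is close to $E$. By polar decomposition, $W$ is there close to a
partial isometry with initial projection $E$. So $Y$ is close to the final
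projection of this partial isometry. If $\eps$ is small enough, $e$ is
therefore a projection equivalent to $E$ over $(0,t_*]$. The trace formula
follows from \eqref{eq:traceE} and continuity of $t\mapsto\tau_t(e)$.
\end{proof}

\section{Passing to a finite classifying space}\label{sec:finite}

In this section, we carry out the embedding in Step~5. We use Sapir's
theorem \cite[Theorem~1.1]{Sa}: a finitely generated group with a recursive
aspherical presentation embeds in a group with a finite aspherical
presentation. Our groups are not two-dimensional, so we first distribute
their relators among finitely many two-dimensional subgroups. We use
throughout that gluing aspherical complexes along $\pi_1$-injective maps of
aspherical complexes preserves asphericity.

\begin{proposition}\label{prop:embed}
Let $\mathcal B$ be a finite aspherical complex with a finite generating
set for its fundamental group. Attach countably many circles at the base
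point, and then $2$-cells along a computable sequence of words. Suppose
that the resulting complex is aspherical and that the generators of
$\pi_1\mathcal B$ are nontrivial in its fundamental group $\bar H$. Let $H$
be a central extension of $\bar H$ by $\zz\cong\Z$ in which all generators
have lifts satisfying the attaching words. Then $H$ embeds in a group $H'$
in which $z$ is central and such that $H'/\zz$ has a finite classifying
space.
\end{proposition}
\begin{proof}
A free group with a computably enumerated basis embeds in a free group
$\langle a,b\rangle$ by sending its $j$th generator to $a^{-j}ba^j$. We
call amalgamation with $\langle a,b\rangle$ along this map
\emph{encoding}. In a classifying space, it replaces the circles of the
basis by two circles.

Let $s_j$ be the attached circles. Add free generators $u_j$. Each of the
families $(u_j)$ and $(u_js_j)$ is a basis of a free subgroup. Encode both.
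Free subgroups lift to the central extension, so the hypotheses persist.
We may thus assume that there are finitely many generators. All have
infinite order, since $\bar H$ has a finite-dimensional classifying space.

\emph{Subdividing the relators.}
Let $x_1\cdots x_l$ be an attaching word; we may assume $l\ge2$. Add free
generators $f_0,\dots,f_l$, separately for each word, and call the
resulting free product $\bar H_1$. Put $e_j=(x_1\cdots x_j)^{-1}f_j$ and
$m_j=f_{j-1}^{-1}f_j$. We call the $e_j,f_j,m_j$ \emph{edges}, identifying
$e_0$ with $f_0$ and $e_l$ with $f_l$. Replace the original $2$-cell by the
cells
\[
 e_{j-1}m_j=x_je_j\quad(\text{upper}),\qquad
 f_{j-1}m_j=f_j\quad(\text{lower}),\qquad 1\le j\le l.
\]
Eliminating the $m_j$ and then the $e_j$ shows that the new complex is a
classifying space for $\bar H_1$.

The \emph{type} of a cell records whether it is upper or lower, the parity
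of $j$, and, for an upper cell, the letter $x_j$. There are finitely many
types. Each edge lies in exactly two cells, of different types; call this
pair of types its \emph{color}. The three edges of a cell do not all have
the same color.

For a type $\mathsf c$, let $Q_{\mathsf c}^0\le\bar H_1$ be generated by the
edges of the cells of that type, and by its letter $x_j$ if the type is
upper. Different cells of one type involve disjoint pairs $f_{j-1},f_j$.
So $Q_{\mathsf c}^0$ is free, and a basis consists of that letter and any
two edges from each cell. In particular, the edges of one color form a
basis of a free subgroup.

\emph{The two-dimensional subgroups.}
Encode the edges of each color, obtaining $\bar H_2\supseteq\bar H_1$. A
classifying space for $\bar H_2$ consists of a finite complex
$\mathcal B_0$, which is $\mathcal B$ with finitely many circles attached,
together with all the upper and lower cells. Every edge whose color
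contains $\mathsf c$ lies in $Q_{\mathsf c}^0$. Let $Q_{\mathsf c}$ be the
group obtained from $Q_{\mathsf c}^0$ by encoding these colors. By the
normal form for amalgams, it embeds in $\bar H_2$.

The group $Q_{\mathsf c}$ is finitely generated and is presented by the
cells of type $\mathsf c$. Its presentation complex
$\mathcal K_{\mathsf c}$ is aspherical, because before encoding it
collapses to a graph. The presentation is recursive: each relator contains
an edge whose color occurs only once in it, and the index of that edge is
at most the cyclically reduced length of the relator.

By Sapir's theorem, $Q_{\mathsf c}$ embeds in a group with a finite
classifying space $\mathcal U_{\mathsf c}$. Glue $\mathcal U_{\mathsf c}$
to the classifying space of $\bar H_2$ along $\mathcal K_{\mathsf c}$, for
each $\mathsf c$. The result is aspherical, and its fundamental group
contains $\bar H_2$. Every $2$-cell outside $\mathcal B_0$ belongs to
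exactly one $\mathcal K_{\mathsf c}$. The result is therefore homotopy
equivalent to $\mathcal B_0$ with each $\mathcal U_{\mathsf c}$ glued along
the finite $1$-skeleton of $\mathcal K_{\mathsf c}$. This is a finite
complex.

\emph{The central extension.}
The formulas defining $e_j$ and $m_j$ can be read using the given lifts.
The lifted attaching words are trivial, so the identification $e_l=f_l$ and
all cell relations hold for the lifts. Hence each $Q_{\mathsf c}$ lifts to
the central extension. We obtain $H'$ by performing the same amalgamations
over $\zz$, starting from $H$ and multiplying every added group by $\zz$.
\end{proof}

\section{Realizing the prescribed trace values}\label{sec:prescribed}

In this section, we prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}. Fix $G$, $e$, and $t_*$ from
Theorem~\ref{thm:onesided}.

For each integer $q\ge1$, take a copy $G_q$ of $G$ and adjoin a central
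$q^n$th root $z$ of its distinguished central element. Amalgamate the
resulting group with $A$ along $\delta_q(A)\zz$, identifying the nilpotent
subgroup of $G_q$ with $\delta_q(A)$. Doing this for all $q$ gives a group
$H$ with central subgroup $\zz$. It contains every $G_q$, and
$G_q\cap\zz=\langle z^{q^n}\rangle$.

The quotient $H/\zz$ is the amalgam of $\bar A$ with copies of $\bar G$
along the maps $\delta_q$. By Proposition~\ref{prop:aspherical}, it has a
classifying space obtained from $B\bar A$ by attaching circles and
$2$-cells. The attaching words are $\lab(w)\delta_q(\hol(w))^{-1}$, with
the first factor written in the letters of $G_q$ and the second in the
generators of $A$. They form a computable sequence and are trivial in $H$.
Let $H'$ be given by Proposition~\ref{prop:embed}, and put
\[
 \Lambda=(H'\times H')/\langle(z,z)\rangle.
\]
This is a central extension of $(H'/\zz)^2$ by $\Z$. Its classifying space
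is a circle bundle over a finite complex, and so is finite up to homotopy.
Both factors $H'$ embed in $\Lambda$. We write $z$ for the image of
$(z,1)$, so that $(1,z)$ maps to $z^{-1}$.

\begin{proposition}\label{prop:beta}
For every sufficiently large integer $q$, the algebra $\Cr(\Lambda)$
contains a projection of trace
\[
 \frac{1}{(2d+1)\binom{2d}{d}\,\bigl(q(q+1)\bigr)^{n(d+1)}}.
\]
\end{proposition}
\begin{proof}
Put $b=q^n$ and $b'=(q+1)^n$. Let $e_1$ be the copy of $e$ for $G_q$ in the
first factor, and $e_2$ the copy for $G_{q+1}$ in the second. These
elements commute. The distinguished central elements of the two groups are
$z^b$ and $z^{-b'}$.

Choose integers $a,a'$ with $a'b-ab'=1$. The arc $I=[a/b,a'/b']$ of $\R/\Z$
has length $1/(bb')$. Near $I$, the spectral parameters for $e_1$ and $e_2$
are
\[
 s=bt-a,\qquad s'=a'-b't.
\]
On $I$, both lie in $[0,1/b]$. If $1/b<t_*$, there is a slightly larger
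open arc $I'$ on which $|s|,|s'|<t_*$. On $I'\setminus I$, one of them is
negative, so $e_1e_2$ vanishes there by Theorem~\ref{thm:onesided}(i).
Choose a continuous $\psi$ supported in $I'$ and equal to $1$ on $I$. Then
\[
 \psi(t)e_1e_2=\one_I(t)e_1e_2.
\]
The left side belongs to $\Cr(\Lambda)$. The right side is a projection by
Theorem~\ref{thm:onesided}(ii).

A product of elements from the two factors lies in $\zz$ only if both do.
Hence $\tau_t(e_1e_2)=\tau_t(e_1)\tau_t(e_2)$, and the trace is
\[
 \int_I(bt-a)^d(a'-b't)^d\,dt
 =\frac{(d!)^2}{(2d+1)!}\,(bb')^{-(d+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Pi=\Lambda*\Z$, and let $r\in(0,1)$ be rational. Take $q$ to be a
large multiple of the denominator of $r$. Proposition~\ref{prop:beta} gives
a projection in $\Cr(\Lambda)$ of trace $1/N$, where $rN$ is an integer.
Its conjugates by the powers of the generator of $\Z$ are freely
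independent.

If $P,Q$ are free projections whose traces have sum less than one, then
$\norm{PQ}<1$ \cite{ABH}. Their join then belongs to the $C^*$-algebra they
generate, and its trace is the sum of their traces. By induction, the join
of $rN$ of the conjugates is a projection in $\Cr(\Pi)$ of trace $r$.

The group $\Pi$ has a finite classifying space. By the reflection trick
\cite[Chapter~11]{Da}, it is a retract of the fundamental group $\pi$ of a
closed aspherical manifold $M$. The inclusion $\Cr(\Pi)\subseteq\Cr(\pi)$
preserves the canonical trace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The trace range of $K_0(\Cr(\pi))$ contains $\Q$, whereas the image of the
Baum--Connes map has integer traces. So $K_0(\Cr(\pi))$ and the cokernel
map onto abelian groups containing $\Q$ and $\Q/\Z$, respectively. Neither
is finitely generated.

In the reflection trick, one thickens $B\Pi$ to a compact manifold and
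takes a fine flag triangulation of its boundary. Let $\mathcal W$ be the
right-angled Coxeter group of the lifted triangulation. Then $\pi$ has
finite index in $\mathcal W\rtimes\Pi$. Fix a vertex $v$ of the lifted
triangulation. The group $\mathcal W\rtimes\Pi$ is a nontrivial amalgam
over the Coxeter subgroup of the link of $v$; one factor is the subgroup of
the star of $v$. Some element of $\Pi$ moves this finite link off itself,
so the edge group meets a conjugate trivially. Such an amalgam is virtually
cyclic or acylindrically hyperbolic \cite[Corollary~2.2]{MO}. Hence $\pi$
is acylindrically hyperbolic.

Since $\pi$ is also torsion-free, Ozawa's theorem \cite{Oz} shows that
$\Cr(\pi)$ is selfless. It is therefore simple, has stable rank one, and
has strict comparison with respect to $\tau_\pi$ \cite[Theorem~3.1]{Ro}.
The last property means that $a$ is Cuntz subequivalent to $b$ whenever
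$d(a)<d(b)$, where $d(a)$ is the trace of the support projection of a
positive element $a$.

For real rank zero, it suffices to show that each hereditary subalgebra
$\mathcal D$ has an approximate unit of projections \cite{BP}. Let
$a\in\mathcal D$ be positive and $\eps>0$. If the spectrum of $a$ omits a
point of $(0,\eps)$, a spectral projection $P\in\mathcal D$ satisfies
$\norm{a-Pa}\le\eps$. Otherwise $d((a-\eps)_+)<d(a)$, and
Theorem~\ref{thm:main} gives a projection with trace strictly between these
numbers. By strict comparison, it is equivalent to a projection
$Q\in\mathcal D$, and $(a-\eps)_+$ is Cuntz subequivalent to $Q$. Since
$\mathcal D$ has stable rank one, a unitary in its unitization conjugates
$(a-2\eps)_+$ into $Q\mathcal DQ$ \cite[Proposition~2.4]{Ror}. The
corresponding conjugate $P$ of $Q$ satisfies $\norm{a-Pa}\le2\eps$.
\end{proof}

\end{document}
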